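\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}

\newcommand{\DD}{\mathbb D}
\newcommand{\BB}{\mathbb B}
\newcommand{\CC}{\mathbb C}
\newcommand{\mass}{\mathbf M}

\begin{document}
\title[Inequalities for Bergman spaces on analytic sets]{Contractive inequalities for Bergman spaces on analytic subsets of the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the contractive inclusions between Hardy and Bergman spaces of the unit disc persist on every analytic subset of a complex ball. The constants are those of the ball of the same dimension, whatever the codimension, topology and singularities of the set. Equality occurs only for reproducing kernels on affine slices. We obtain the corresponding results for convex functionals and for the measures of level sets. The proofs rest on a sharp isoperimetric inequality for cycles of arbitrary codimension in complex hyperbolic space.
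\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}
Contractive inequalities between spaces of analytic functions originate in the theory of minimal surfaces. Carleman \cite{Car21} deduced the isoperimetric inequality for minimal discs from the estimate $\|f\|_{A^2(\DD)}\leq\|f\|_{H^1(\DD)}$, which Burbea \cite{Burbea87} later extended to integer weights. Motivated by Dirichlet series, Bayart, Brevig, Haimi, Ortega-Cerd\`a and Perfekt \cite{BBHOP} studied the general inequality
\begin{equation}\label{eq:disc}
\|f\|_{A^q_\beta(\DD)}\leq\|f\|_{A^p_\alpha(\DD)},\qquad 0<p\leq q<\infty,\quad q/\beta\leq p/\alpha.
\end{equation}
Here $A^p_\alpha(\DD)$ has the weight $(\alpha-1)(1-|z|^2)^{\alpha-2}$, and $A^p_1=H^p$. Their Theorem~1 gives \eqref{eq:disc} for $\beta=\alpha+1$ and $\alpha\geq(1+\sqrt{17})/4$, and they asked whether it holds for all $\alpha,\beta\geq1$.

Kulikov \cite{Kulikov22} answered this question, and settled a conjecture of Lieb and Solovej \cite{LS21} as well, by applying the hyperbolic isoperimetric inequality to level sets. In the unit ball $\BB_n$ of $\CC^n$, the same results were obtained by Li and Su \cite{LiSu} (see also Singh \cite{Singh}) under the assumption that geodesic balls are isoperimetric in complex hyperbolic space. Kalaj \cite{Kalaj26} has recently proved that assumption.

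The purpose of this paper is to replace the disc and the ball by an arbitrary analytic set $X\subset\BB_N$ of pure dimension $n$. We show in Section~\ref{sec:ineq} that
\[\|f\|_{A^q_\beta(X)}\leq\|f\|_{A^p_\alpha(X)},\qquad 0<p\leq q<\infty,\quad \alpha,\beta\geq n,\quad q/\beta\leq p/\alpha,\]
where the norms are formed with the invariant volume of $X$ and the normalizing constants of $\BB_n$. Nothing is assumed about $N$, the singularities, the topology or the boundary behaviour of $X$. The class of such sets is large. For instance, every bounded strictly pseudoconvex domain with $C^2$ boundary is biholomorphic to one of them \cite{Forstneric86,Low85}. We also find the cases of equality, and we extend Kulikov's monotonicity theorem and his inequality for convex functionals.

Section~\ref{sec:iso} supplies the geometric input, namely that $X$ obeys the isoperimetric inequality of $\BB_n$. Since deformations destroy analyticity, we prove more: the inequality holds for all $(2n-1)$-cycles, if the enclosed volume is measured by the $n$th power of the K\"ahler form. We use the radial stretches introduced by Kalaj for hypersurfaces. The new points are that these maps act explicitly on the K\"ahler volume in every codimension, that their second variation keeps its sign on all $(2n-1)$-planes, and that one can conclude from a minimizing sequence and Almgren's Euclidean inequality \cite{Almgren86}. To our knowledge the isoperimetric inequality is new for $2\leq n<N$. We do not use the results of \cite{Kalaj26}.

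\subsection*{Notation} Throughout, $1\leq n\leq N$ are integers, and $\BB_n$ is identified with $\BB_n\times\{0\}\subset\BB_N$. We write $t_+=\max(t,0)$. By a \emph{cycle} we mean a compactly supported integral current without boundary, and $\mass$ denotes mass. We refer to \cite{Federer69,Simon83} for currents and to \cite{Chirka89} for analytic sets.

\section{Inequalities of Carleman and Kulikov on analytic sets} \label{sec:ineq}
\subsection{Preliminaries} Set
\[\psi(z)=-\log(1-|z|^2),\qquad \omega=\frac i2\,\partial\bar\partial\psi.\]
We equip $\BB_N$ with the metric $g$ whose K\"ahler form is $\omega$. It has holomorphic sectional curvature $-4$. Let $\varphi_a$ be the standard involution of $\BB_N$ exchanging $0$ and $a$ (see \cite[Ch.~2]{Rudin80}). It preserves $\omega$, maps affine slices to affine slices, and satisfies
\[1-|\varphi_a(z)|^2=(1-|z|^2)|k_a(z)|^2,\qquad k_a(z)=\frac{\sqrt{1-|a|^2}}{1-\langle z,a\rangle}.\]

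Let $X$ be a closed analytic subset of $\BB_N$ of pure dimension $n$. By Cartan's theorem, the holomorphic functions on $X$ are the restrictions of holomorphic functions in $\BB_N$. We give the regular part of $X$ the measure $\mu=\pi^{-n}\omega^n$, and $\nabla$ and $\Delta$ refer to the induced metric. Then
\begin{equation}\label{eq:psi}
\Delta\psi=4n,\qquad |\nabla\psi|\leq2|z|,
\end{equation}
with equality in the second relation precisely where the radial vector is tangent to $X$. Integration over $X$ is a closed current by Lelong's theorem. Hence Green's formula holds for smooth ambient functions, one of which has compact support on $X$. If $X=\BB_n$, then $\mu$ is $(1-|z|^2)^{-n-1}$ times normalized Lebesgue measure, and $\mu(\{\psi<t\})=(e^t-1)^n$.

For $0<p<\infty$ and $\alpha>n$, let $A^p_\alpha(X)$ consist of the holomorphic functions on $X$ for which
\[\|f\|_{A^p_\alpha(X)}^p=c_\alpha\int_X|f(z)|^p(1-|z|^2)^\alpha\,d\mu(z)<\infty,\qquad c_\alpha=\frac{\Gamma(\alpha)}{n!\,\Gamma(\alpha-n)}.\]
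The role of the integral means is played by
\[M(t)=\frac1{(e^t-1)^n}\int_{X\cap\{\psi<t\}}|f|^p\,d\mu,\qquad t>0.\]
We need the following version of Lelong's monotonicity formula.

\begin{lem}\label{lem:means}
The function $M$ is non-decreasing. If $0\in X$, then $M(0^+)\geq|f(0)|^p$. If moreover $M\equiv|f(0)|^p>0$, then some irreducible component $X_0$ of $X$ is the intersection of $\BB_N$ with a linear subspace, $f$ is constant on $X_0$, and $f=0$ on $X\setminus X_0$.
\end{lem}
\begin{proof}
Let $F=|f|^p$ and $A(t)=(e^t-1)^nM(t)$. Choose $\theta$ on $[0,\infty)$, vanishing for large arguments, such that $\theta''$ is an arbitrary non-negative element of $C_c^\infty(0,\infty)$. The functions $F_\varepsilon=(|f|^2+\varepsilon)^{p/2}$ satisfy $\Delta F_\varepsilon\geq0$, and $\Delta F_\varepsilon\to|\nabla F|^2/F$ where $F>0$. We apply Green's formula to $F_\varepsilon$ and $\theta(\psi)$. By Fatou's lemma and \eqref{eq:psi},
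\begin{multline}\label{eq:lelong}
\int_{\{F>0\}}\Big(\theta(\psi)\frac{|\nabla F|^2}{F}+\theta''(\psi)\big(4|z|^2-|\nabla\psi|^2\big)F\Big)\,d\mu\\
\leq4\int_0^\infty\theta''(t)\big((1-e^{-t})\,dA(t)-nA(t)\,dt\big).
\end{multline}
The measure on the right is $(1-e^{-t})(e^t-1)^n\,dM(t)$, so $M$ is non-decreasing. If $0\in X$, then $M(0^+)$ is $|f(0)|^p$ times the Lelong number of $X$ at $0$. This number is a positive integer, and it equals $1$ only at regular points.

Suppose that $M\equiv|f(0)|^p>0$. Then $0$ is a regular point, lying on a single component $X_0$. The first part applies to $X_0$ alone, so $f$ vanishes on the other components. By \eqref{eq:lelong}, $f$ is constant on $X_0$ and the radial vector field is tangent to $X_0$. Near the origin, $X_0$ is therefore a smooth cone and coincides with its tangent space. The identity principle finishes the proof.
\end{proof}

Integrating by parts, we have
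\begin{equation}\label{eq:average}
\|f\|_{A^p_\alpha(X)}^p=\int_0^\infty M(t)\,\alpha c_\alpha e^{-\alpha t}(e^t-1)^n\,dt,
\end{equation}
which is the average of $M$ against a probability density. The quotient of two such densities is monotone in $t$, and the mass escapes to infinity as $\alpha\to n^+$. Hence the norm is non-increasing in $\alpha$, and we define the Hardy space $H^p(X)=A^p_n(X)$ by
\[\|f\|_{H^p(X)}^p=\sup_{t>0}M(t)=\lim_{\alpha\to n^+}\|f\|_{A^p_\alpha(X)}^p.\]
For $X=\DD$ or $X=\BB_n$ these are the usual spaces.

To $f\in A^p_\alpha(X)$ we attach the function
\begin{equation}\label{eq:u}
u(z)=|f(z)|^p(1-|z|^2)^\alpha.
\end{equation}
Replacing $X$ by $\varphi_a(X)$ and $f$ by $k_a^{2\alpha/p}f\circ\varphi_a$ turns $u$ into $u\circ\varphi_a$. This preserves the norm for $\alpha>n$. It does so for $\alpha=n$ too, since $|k_a|^{\varepsilon}\to1$ uniformly as $\varepsilon\to0$. Moving a point $a\in X$ to the origin, we get from Lemma~\ref{lem:means} that
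\begin{equation}\label{eq:point}
u(a)\leq\|f\|^p_{A^p_\alpha(X)}\qquad\text{and}\qquad u(a)\leq\frac{e^\alpha}{(e-1)^n}\int_{X\cap\{\psi\circ\varphi_a<1\}}u\,d\mu.
\end{equation}
If $\alpha>n$, the second estimate shows that $u(a)\to0$ as $|a|\to1$.

\subsection{Contractive inclusions of Bergman spaces} We call $f$ an \emph{affine kernel} if some irreducible component $X_0$ of $X$ is the intersection of $\BB_N$ with a complex affine subspace, if $f=0$ on $X\setminus X_0$, and if there are $C\neq0$ and $\xi\in X_0$ such that
\[f(z)=\frac{C}{(1-\langle z,\xi\rangle)^{2\alpha/p}},\qquad z\in X_0.\]
The following is our main result.

\begin{thm}\label{thm:main}
Let $X$ be a closed analytic subset of $\BB_N$ of pure dimension $n$. Suppose that $0<p\leq q<\infty$, that $\alpha,\beta\geq n$ and that $q/\beta\leq p/\alpha$. Then
\[\|f\|_{A^q_\beta(X)}\leq\|f\|_{A^p_\alpha(X)},\qquad f\in A^p_\alpha(X).\]
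If $p<q$ and $q/\beta=p/\alpha$, a non-zero $f$ gives equality if and only if it is an affine kernel.
\end{thm}

The choice $X=\DD$ recovers \cite[Thm.~1]{BBHOP} and Kulikov's extension of it, while $X=\BB_n$ recovers the inequality of \cite{Kalaj26,LiSu}. Theorem~\ref{thm:main} will be derived from a comparison of distribution functions.

\begin{thm}\label{thm:convex}
Suppose that $\|f\|_{A^p_\alpha(X)}=1$, and let $u$ be given by \eqref{eq:u}.
\begin{enumerate}
\item[(a)] If $\alpha>n$ and $\Phi$ is continuous and convex on $[0,1]$ with $\Phi(0)=0$, then
\[\int_X\Phi(u)\,d\mu\leq\int_{\BB_n}\Phi\big((1-|z|^2)^\alpha\big)\,d\mu.\]
If $\Phi$ is not linear and the right hand side is finite, then equality holds if and only if $f$ is an affine kernel.
\item[(b)] If $\alpha=n$, then $\mu(\{u>t\})\leq(t^{-1/n}-1)_+^n$ for every $t>0$.
\end{enumerate}
\end{thm}

With $\Phi(t)=t\log t$, part (a) is the Wehrl entropy inequality on $X$. It also contains an inequality of Faber--Krahn type.

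\begin{cor}
Let $\alpha>n$ and $f\in A^p_\alpha(X)$. If $E\subset X$ has the same finite positive $\mu$-measure as a centred ball $B\subset\BB_n$, then
\[\int_E|f|^p(1-|z|^2)^\alpha\,d\mu\leq\|f\|^p_{A^p_\alpha(X)}\int_B(1-|z|^2)^\alpha\,d\mu.\]
\end{cor}
\begin{proof}
Normalize $f$ and write $B=\{(1-|z|^2)^\alpha>t\}$. The left hand side is at most $t\mu(E)+\int_X(u-t)_+\,d\mu$, and Theorem~\ref{thm:convex} applies.
\end{proof}

To prepare for the proofs, we formulate the isoperimetric inequality. Let $\lambda=\frac i4(\bar\partial-\partial)\psi$, so that $d\lambda=\omega$. For a $(2n-1)$-cycle $\Sigma$ in $\BB_N$, put
\[V(\Sigma)=\frac1{\pi^n}\int_\Sigma\lambda\wedge\omega^{n-1},\qquad P(\Sigma)=\frac{(n-1)!}{2\pi^n}\,\mass(\Sigma),\]
where the mass is computed in the metric $g$. If $\Sigma=\partial Q$, then $V(\Sigma)=\pi^{-n}\int_Q\omega^n$. Thus both quantities are M\"obius invariant. A geodesic sphere of radius $r$ in $\BB_n$ has $V=\sinh^{2n}r$ and $P=\sinh^{2n-1}r\cosh r$. In other words $P=I(V)$, where
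\[I(v)=\sqrt{v^2+v^{2-1/n}}.\]

\begin{thm}\label{thm:iso}
Every $(2n-1)$-cycle $\Sigma$ in $\BB_N$ satisfies $P(\Sigma)\geq I(|V(\Sigma)|)$.
\end{thm}

The proof is postponed to Section~\ref{sec:iso}. Granting it, we can use the level set method of Kulikov \cite{Kulikov22}, which goes back to Nicola and Tilli \cite{NT22}; see also \cite{KNOT,LiSu}. Write $\mu_u(t)=\mu(\{u>t\})$.

\begin{thm}\label{thm:mono}
Let $\alpha>n$, and let $f$ be a non-zero element of $A^p_\alpha(X)$. Then
\[G(t)=t^{1/\alpha}\big(1+\mu_u(t)^{1/n}\big)\]
is non-increasing for $0<t<\max u$.
\end{thm}
\begin{proof}
Put $w=\alpha^{-1}\log u$ and $W(y)=\mu(\{w>y\})$, and let $a<b<\max w$. The set $\{w\geq a\}\subset X$ is compact by \eqref{eq:point}. Near it $w$ is smooth, and $\Delta w=-4n$. We apply Green's formula to $w$ and to smooth approximations of $\min((w-a)_+,b-a)$, obtaining
\[\int_{\{a<w<b\}}|\nabla w|^2\,d\mu=4n\int_a^bW(y)\,dy.\]
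For almost every $y$, integration over $X\cap\{w>y\}$ is an integral current. Its boundary $\Sigma_y$ satisfies $V(\Sigma_y)=W(y)$. The coarea formula for slices \cite[\S28]{Simon83} and Theorem~\ref{thm:iso} give
\[\int_{\{a<w<b\}}|\nabla w|\,d\mu=2n\int_a^bP(\Sigma_y)\,dy\geq2n\int_a^bI(W(y))\,dy.\]
By the Cauchy--Schwarz inequality,
\[n\Big(\int_a^bI(W)\,dy\Big)^2\leq\big(W(a)-W(b)\big)\int_a^bW\,dy.\]
Letting $b\to a$, we find that $-W'\geq n(W+W^{1-1/n})$ almost everywhere. This says that the non-increasing function $\log(1+W^{1/n})$ has derivative at most $-1$ almost everywhere. Therefore $y+\log(1+W(y)^{1/n})$ is non-increasing.
\end{proof}

The cases of equality will be read off from the pointwise estimate, as in \cite{Frank23,KNOT}.

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
The distribution function of $(1-|z|^2)^\alpha$ on $\BB_n$ is $\mu_0(t)=(t^{-1/\alpha}-1)_+^n$.

(a) Let $T=\max u$, so that $T\leq1$ by \eqref{eq:point}. Suppose that $T=1$, and move a maximum point to the origin. Then \eqref{eq:average} forces $M\equiv|f(0)|^p=1$, and Lemma~\ref{lem:means} shows that the original function is an affine kernel. Conversely, a normalized affine kernel has $\mu_u=\mu_0$ by M\"obius invariance, and so gives equality.

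Now suppose that $T<1$. We have $\int_0^1\mu_u=\int_0^1\mu_0=1/c_\alpha$, while $\mu_u=0<\mu_0$ on $(T,1)$. Hence $G>1$ somewhere in $(0,T)$. By Theorem~\ref{thm:mono}, there is $t_*\in(0,T]$ such that $\mu_u>\mu_0$ on $(0,t_*)$ and $\mu_u\leq\mu_0$ on $(t_*,1)$. If $\Phi'$ denotes the right derivative, then
\[\big(\Phi'(t)-\Phi'(t_*)\big)\mu_u(t)\leq\big(\Phi'(t)-\Phi'(t_*)\big)\mu_0(t),\qquad 0<t<1.\]
Integration yields the inequality, where the value $-\infty$ is allowed. Equality of finite values requires $\Phi'=\Phi'(t_*)$ almost everywhere on $(0,t_*)\cup(T,1)$, and then $\Phi$ is linear.

(b) If the assertion fails at $t$, then $\mu_u(t)>0$ and $t^{1/n}(1+\mu_u(t)^{1/n})>C$ for some $C>1$. For $\gamma>n$, let $u_\gamma=|f|^p(1-|z|^2)^\gamma$. These functions increase to $u$ as $\gamma\to n^+$. For $\gamma$ close to $n$ and $0<y<t$, Theorem~\ref{thm:mono} therefore gives
\[\mu_{u_\gamma}(y)\geq(Cy^{-1/\gamma}-1)_+^n\geq C^n(y^{-1/\gamma}-1)_+^n.\]
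Consequently,
\[1\geq\|f\|^p_{A^p_\gamma(X)}\geq C^n\,c_\gamma\int_0^t(y^{-1/\gamma}-1)_+^n\,dy.\]
The right hand side tends to $C^n>1$, because $c_\gamma\int_0^1(y^{-1/\gamma}-1)^n\,dy=1$ and $c_\gamma\to0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The norm is non-increasing in $\beta$, so we may assume that $\beta=\alpha q/p$ and $p<q$. If $\|f\|_{A^p_\alpha(X)}=1$, then the relevant part of Theorem~\ref{thm:convex} gives
\[\|f\|_{A^q_\beta(X)}^q=c_\beta\int_Xu^{q/p}\,d\mu\leq c_\beta\int_{\BB_n}(1-|z|^2)^\beta\,d\mu=1.\]
Affine kernels give equality by M\"obius invariance. For $\alpha>n$ the converse is part of Theorem~\ref{thm:convex}. For $\alpha=n$, choose $p<p'<q$ and put $\alpha'=np'/p$. Equality then also holds between the norms of $A^{p'}_{\alpha'}(X)$ and $A^q_\beta(X)$, and $\alpha'/p'=n/p$.
\end{proof}

Although equality is exceptional, the constant $1$ is typically the best one for the individual set $X$.

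\begin{thm}
Let $X=X'\cap\BB_N$, where $X'\subset\CC^N$ is algebraic of pure dimension $n$. Suppose that $X'$ is smooth and transversal to the unit sphere at some point $e$ of the sphere. If $\alpha>n$, $p\leq q$ and $q/\beta=p/\alpha$, then the inclusion of $A^p_\alpha(X)$ in $A^q_\beta(X)$ has norm exactly $1$.
\end{thm}
\begin{proof}
Let $a=re$, and let $M_a$ be the mean of the function $1$ on $\varphi_a(X)$. It suffices to prove that $M_a\to1$ pointwise and boundedly as $r\to1$. Indeed, by \eqref{eq:average} and M\"obius invariance, both norms of $k_a^{2\alpha/p}$ then tend to $1$.

On a sphere $|z|=\rho$, the form $\lambda$ is $(1-\rho^2)^{-1}$ times its Euclidean counterpart. By Stokes' theorem, $M_a$ is thus the Euclidean density ratio of $\varphi_a(X)$ in a centred ball. Since $\varphi_a$ is projective, this ratio is at most the degree of $X'$.

Choose unitary coordinates $(z_1,z',z'')\in\CC\times\CC^{n-1}\times\CC^{N-n}$ in which $e=(1,0,0)$ and $T_eX'\cap e^\perp$ is the $z'$-space. Near $e$, the set $X'$ is a graph on which $z''=O(|1-z_1|+|z'|^2)$. If $z=\varphi_a(w)$, then
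\[z_1=\frac{r-w_1}{1-rw_1},\qquad(z',z'')=-\frac{\sqrt{1-r^2}}{1-rw_1}\,(w',w'').\]
On each compact subset of $\BB_N$, it follows that $\varphi_a(X)$ is a holomorphic graph with $w''=O(\sqrt{1-r})$. Hence $M_a(t)\to1$ for every $t$.
\end{proof}

\begin{question}
In the disc, Brevig, Kulikov, Seip and Zlotnikov \cite{BKSZ} have continued \eqref{eq:disc} along the line $q/\beta=p/\alpha$ to the Dirichlet range $0<\alpha<1$. Our argument does not reach $\alpha<n$. Is there a version of Theorem~\ref{thm:main} in that range?
\end{question}

\section{The isoperimetric inequality in arbitrary codimension} \label{sec:iso}
\subsection{Preliminaries} Put $k=2n-1$ and $s=|z|^2$. We use the polar coordinates
\[\zeta=\frac z{|z|},\qquad R=\frac{|z|}{\sqrt{1-|z|^2}},\]
so that $R\zeta$ ranges over $\CC^N$. On the unit sphere, let $\vartheta=\operatorname{Im}\langle d\zeta,\zeta\rangle$ and $g_H=|d\zeta|^2-\vartheta^2$. Computing at a point of the first coordinate axis, we find that
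\begin{equation}\label{eq:polar}
g=\nu_1^2+\nu_2^2+R^2g_H,\qquad\nu_1=\frac{dR}{\sqrt{1+R^2}},\qquad\nu_2=R\sqrt{1+R^2}\,\vartheta,
\end{equation}
and that $\lambda=\frac12R^2\vartheta=\frac12\sqrt s\,\nu_2$. In particular, $\omega$ is the standard K\"ahler form of $\CC^N$ in the variable $R\zeta$.

Given a $k$-plane $\Pi$ at a point $z\neq0$, let $b_1$ and $b_2$ be the restrictions of $\nu_1$ and $\nu_2$ to $\Pi$, and set
\[\tau=|b_1|^2,\qquad\sigma=|b_2|^2,\qquad\chi=\langle b_1,b_2\rangle.\]
The covectors $\nu_1$ and $\nu_2$ are orthonormal. The Cauchy--Schwarz inequality on $\Pi$ and on $\Pi^\perp$ therefore gives
\begin{equation}\label{eq:chi}
\chi^2\leq\tau\sigma,\qquad\chi^2\leq(1-\tau)(1-\sigma).
\end{equation}

For a $k$-cycle $\Sigma$, let $dP$ and $dV$ be the measures on $\Sigma$ whose integrals define $P(\Sigma)$ and $V(\Sigma)$. The second one is signed. We evaluate $\tau$ and $\sigma$ on the approximate tangent planes of $\Sigma$. Choose an orthonormal basis of such a plane in which $\lambda$ annihilates all vectors but the first. Wirtinger's inequality for $\omega^{n-1}$ then shows that
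\begin{equation}\label{eq:wirtinger}
|dV|\leq\sqrt{s\sigma}\,dP\leq dP.
\end{equation}

We will use two published filling theorems. The first is due to Almgren \cite{Almgren86}: every $k$-cycle $\Sigma$ in a Euclidean space of any dimension bounds an integral current whose mass is at most that of the flat $(k+1)$-ball with boundary area $\mass(\Sigma)$. The second is due to Gromov \cite{Gromov83} (see \cite{Wenger05} for integral currents): every $k$-cycle $\Sigma$ in a complete simply connected manifold of non-positive curvature bounds an integral current $Q$ with $\mass(Q)\leq C\,\mass(\Sigma)^{1+1/k}$, where $C$ is independent of $\Sigma$. By projecting onto a ball, we may take $Q$ compactly supported. We combine these results by a cutting argument in the manner of B\'erard and Meyer \cite{BM82}.

\begin{lem}\label{lem:small}
For every $\varepsilon>0$ there is $\delta>0$ such that each $k$-cycle in $\BB_N$ with $P(\Sigma)\leq\delta$ satisfies $|V(\Sigma)|\leq(1+\varepsilon)P(\Sigma)^{1+1/k}$.
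\end{lem}
\begin{proof}
In the variable $R\zeta$, the theorems of Almgren and Wirtinger give $|V|\leq P_0^{1+1/k}$, where $P_0$ is defined like $P$ but with the Euclidean metric. The two metrics agree at the origin. By M\"obius invariance, there is thus $\rho>0$ such that
\begin{equation}\label{eq:local}
|V|\leq(1+\varepsilon/2)P^{1+1/k}
\end{equation}
for all cycles supported in a closed geodesic ball of radius $2\rho$.

Let $Q$ be Gromov's filling of $\Sigma$. Cover its support by finitely many geodesic balls $B(a_i,\rho)$ with $\rho$-separated centres. Define $Q_i$ inductively as the restriction of $Q-Q_1-\cdots-Q_{i-1}$ to $B(a_i,\rho_i)$. By slicing, we can choose $\rho_i\in(\rho,2\rho)$ so that $Q_i$ is integral and the new slice has mass at most $\rho^{-1}\|Q\|(B(a_i,2\rho))$. Then $Q=\sum_iQ_i$. Since the balls $B(a_i,2\rho)$ have bounded overlap,
\[\sum_i\mass(\partial Q_i)\leq\mass(\Sigma)+C_\rho\mass(Q)\leq\mass(\Sigma)\big(1+C_\rho C\,\mass(\Sigma)^{1/k}\big).\]
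We conclude by applying \eqref{eq:local} to each $\partial Q_i$ and using $\sum x_i^{1+1/k}\leq(\sum x_i)^{1+1/k}$.
\end{proof}

The next lemma is an instance of Hersch's centre of mass argument \cite{Hersch70}.

\begin{lem}\label{lem:centre}
Every $k$-cycle with $V(\Sigma)>0$ has a M\"obius image on which $\int\zeta\,dV=0$.
\end{lem}
\begin{proof}
For the image under $\varphi_a$, the integral equals
\[Z(a)=\frac1{\pi^n}\int_\Sigma\frac{\varphi_a}{|\varphi_a|}\,\varphi_a^*\lambda\wedge\omega^{n-1}.\]
The form $\zeta\lambda$ is continuous at the origin, so $Z$ is continuous. As $|a|\to1$, we have $\varphi_a-a\to0$ uniformly on the support of $\Sigma$, while $|\varphi_a^*\lambda|\leq1/2$. By the invariance of $V$, it follows that $Z(a)-V(\Sigma)a\to0$ uniformly. Brouwer's theorem now provides a zero of $Z$.
\end{proof}

\subsection{Radial stretches} Following Kalaj \cite{Kalaj26}, we associate with a smooth real function $h$ on the unit sphere the map
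\[S_h(R\zeta)=e^{h(\zeta)}R\zeta.\]
It is locally bi-Lipschitz, and smooth away from the origin, so it takes cycles to cycles. Since $S_h^*\lambda=e^{2h}\lambda$ and $\lambda\wedge\lambda=0$, we have in every codimension that
\begin{equation}\label{eq:volume}
V(S_h\Sigma)=\int_\Sigma e^{2nh}\,dV.
\end{equation}
Put $E(t)=1+s(e^{2t}-1)$. From \eqref{eq:polar} we get
\[S_h^*g=e^{2h}\Big(E(h)^{-1}\big(\nu_1+\sqrt s\,dh\big)^2+E(h)\nu_2^2+R^2g_H\Big).\]
Hence $P(S_h\Sigma)=\int_\Sigma J(h,\sqrt s\,dh)\,dP$, where for $t\in\mathbb R$ and a covector $\eta$ on the tangent plane $\Pi$,
\[J(t,\eta)=e^{kt}\det\Big(\mathrm{Id}_\Pi-b_1^2+E(t)^{-1}(b_1+\eta)^2+(E(t)-1)b_2^2\Big)^{1/2}.\]
Here $b^2$ stands for $b\otimes b$. The parameters $s$, $b_1$ and $b_2$ are bounded by $1$, so the derivatives of $J$ near $(0,0)$ are bounded independently of the point and the plane.

Let $x_1,\ldots,x_{2N}$ be the real coordinates of $\zeta$, and let $\eta_i=\sqrt s\,dx_i$. Then
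\begin{equation}\label{eq:frame}
\sum_ix_i^2=1,\qquad\sum_ix_i\eta_i=0,\qquad\sum_i\eta_i^2=s\,|d\zeta|^2=(1-s)(g-\nu_1^2-s\nu_2^2).
\end{equation}
In particular $|\eta_i|\leq1$. Define
\[L=\frac{d}{dt}J(t,0)\Big|_{t=0},\qquad K=\sum_{i=1}^{2N}\frac{d^2}{dt^2}J(tx_i,t\eta_i)\Big|_{t=0}.\]

\begin{lem}\label{lem:trace}
We have $L=k+s(\sigma-\tau)$. If $n\geq2$, then $K-2nL\leq-\tau^2$.
\end{lem}
\begin{proof}
The determinant of a rank two perturbation of the identity is explicit, and we find that
\begin{align*}
J(0,\eta)^2&=(1+\langle b_1,\eta\rangle)^2+(1-\tau)|\eta|^2,\\
J(t,0)^2&=e^{2kt}\Big(\big(1+(E^{-1}-1)\tau\big)\big(1+(E-1)\sigma\big)+E^{-1}(E-1)^2\chi^2\Big).
\end{align*}
The first two derivatives of $\frac12\log E$ at $0$ are $s$ and $2s(1-s)$. This gives the formula for $L$. It also shows that the second derivative of $\log J(t,0)$ at $0$ is
\[L_2=2s(1-s)(\sigma-\tau)+2s^2\big(\sigma(1-\sigma)+\tau(1-\tau)+2\chi^2\big).\]
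The second derivative of $J(0,t\eta)$ at $0$ is $(1-\tau)|\eta|^2$. By \eqref{eq:frame}, the mixed derivatives cancel in the sum defining $K$, and the trace of $\sum\eta_i^2$ on $\Pi$ is $(1-s)(k-\tau-s\sigma)$. Hence
\[K=L^2+L_2+(1-\tau)(1-s)(k-\tau-s\sigma).\]
Put $\delta=1-\sigma$ and $\kappa=\tau+\delta$, so that $L=k+s-s\kappa$. On expanding, the terms free of $\tau$, $\delta$ and $\chi$ cancel, and we are left with
\begin{multline}\label{eq:trace}
K-2nL=-2ns\kappa+s^2\big(2\kappa-(\delta-\tau)^2+4\chi^2\big)\\
-(1-s)\big((k-s)\tau+(1-\tau)(\tau-s\delta)\big).
\end{multline}
Adding the two inequalities in \eqref{eq:chi} gives $2\chi^2\leq\kappa-2\tau\delta$. Thus the bracket multiplying $s^2$ is at most $4\kappa-\kappa^2$. Since $k\geq3$, the bracket multiplying $1-s$ is at least $2\tau-s\kappa$. Since $2n\geq4$, we conclude that
\begin{align*}
K-2nL&\leq-3s(1-s)\kappa-s^2\kappa^2-2(1-s)\tau\\
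&\leq-\big(s^2+2(1-s)\big)\tau^2\leq-\tau^2.\qedhere
\end{align*}
\end{proof}

For $N=n$, formula \eqref{eq:trace} reduces to the complex trace identity of \cite{Kalaj26}. What matters here is that $N$ does not appear in it.

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Assume first that $n\geq2$. Let $c$ be the infimum of $P(\Sigma)/I(V(\Sigma))$ over all $k$-cycles with $V(\Sigma)>0$. As we may reverse orientations, it suffices to show that $c\geq1$. Suppose that $c<1$, and choose a minimizing sequence $\Sigma_j$. Write $V_j=V(\Sigma_j)$ and $P_j=P(\Sigma_j)$.

We have $P_j\geq V_j$ by \eqref{eq:wirtinger}, and $I(v)/v\to1$ as $v\to\infty$. Hence $V_j$ is bounded. If $V_j\to0$ along a subsequence, then $P_j\to0$ along it. Since $I(v)\sim v^{k/(k+1)}$ as $v\to0$, Lemma~\ref{lem:small} would give $c\geq1$. We may therefore assume that
\[V_j\to v\in(0,\infty),\qquad P_j\to cI(v).\]
By Lemma~\ref{lem:centre}, we may also assume that $\int_{\Sigma_j}x_i\,dV=0$ for all $i$ and $j$.

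We now test the inequality $P(S_h\Sigma_j)\geq cI(V(S_h\Sigma_j))$ with small $h$. The error terms below are uniform in $j$, by \eqref{eq:wirtinger} and the bounds on the derivatives of $J$. For the constant function $h=t$, we obtain
\[P_j+t\int_{\Sigma_j}L\,dP\geq cI(V_j)+2nc\,V_jI'(V_j)\,t+O(t^2).\]
Letting $j\to\infty$, and then $t\to0$ from either side, we see that
\begin{equation}\label{eq:first}
\lim_{j\to\infty}\int_{\Sigma_j}L\,dP=2nc\,vI'(v).
\end{equation}
For $h=\pm tx_i$, formula \eqref{eq:volume} and the centring give
\[V(S_h\Sigma_j)=V_j+2n^2t^2\int_{\Sigma_j}x_i^2\,dV+O(|t|^3).\]
We average over the two signs and sum over $i$, which yields
\[2NP_j+\frac{t^2}2\int_{\Sigma_j}K\,dP\geq2NcI(V_j)+2n^2c\,V_jI'(V_j)\,t^2+O(|t|^3).\]
Taking limits in the same order, we get
\begin{equation}\label{eq:second}
\liminf_{j\to\infty}\int_{\Sigma_j}K\,dP\geq4n^2c\,vI'(v).
\end{equation}

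By \eqref{eq:first}, \eqref{eq:second} and Lemma~\ref{lem:trace}, we have $\int_{\Sigma_j}\tau^2\,dP\to0$. As $P_j$ is bounded, also $\int_{\Sigma_j}\tau\,dP\to0$. We insert this in \eqref{eq:first} and use the identity $2n\,vI'(v)=kI(v)+v^2/I(v)$. The result is
\[\lim_{j\to\infty}\int_{\Sigma_j}s\sigma\,dP=\frac{c\,v^2}{I(v)}.\]
Finally, \eqref{eq:wirtinger} and the Cauchy--Schwarz inequality give
\[v^2=\lim_{j\to\infty}V_j^2\leq\lim_{j\to\infty}P_j\int_{\Sigma_j}s\sigma\,dP=c^2v^2,\]
which contradicts $c<1$.

When $n=1$, the classical solution of Dido's problem applies. A $1$-cycle is a countable sum of closed Lipschitz curves whose lengths add up to its mass \cite[4.2.25]{Federer69}. Since $I(v)=\sqrt{v^2+v}$ is increasing and subadditive, it is enough to treat one closed curve, with $V=v>0$.

Minimize $\int_0^1|\gamma'|_g^2$ among closed $W^{1,2}$ curves with $V(\gamma)=v$. By invariance we can arrange that $\gamma(0)=0$. A minimizer then exists, because $V$ is weakly continuous. The first variation of $V$ does not vanish at a non-constant curve. So the minimizer is a smooth solution of $\nabla_{\gamma'}\gamma'=\ell\,i\gamma'$ for a real constant $\ell$, and it has constant speed. By uniqueness for this equation, it stays in the totally geodesic disc $\BB_N\cap\CC\gamma'(0)$. There it is a closed curve of constant geodesic curvature, that is, a circle traversed $m\geq1$ times. Hence $P(\gamma)=mI(v/m)\geq I(v)$. Parametrizing any competitor with constant speed, we see that it is at least as long as $\gamma$.
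\end{proof}

\begin{remark}
In Theorem~\ref{thm:iso}, the K\"ahler volume cannot be replaced by the suitably normalized least mass of a filling. If $N\geq2n$, then $\BB_N$ contains a totally geodesic real hyperbolic space of dimension $2n$ and curvature $-1$. For large balls in this space, the ratio of boundary area to volume tends to $2n-1$, whereas it exceeds $2n$ for all balls in $\BB_n$. The complex structure of $X$ is thus essential.
\end{remark}

\end{document}
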